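# Cover times of directed graphs up to a universal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that computes, within a universal constant factor, the cover time of any finite irreducible Markov chain, and in particular of any strongly connected digraph. Ding, Lee and Peres proved this for reversible chains, using a formula that fails without reversibility. We also show that the Talagrand functional in their formula governs, for every chain, the time needed to visit all states many times.

## 1. Introduction

Let $P$ be an irreducible transition matrix on a set $V$ of $n\ge2$ states, with stationary law $\pi$. Let $H(x,y)$ be the expected hitting time and $\kappa(x,y)=H(x,y)+H(y,x)$ the commute time, which is a metric. The cover time $t_{\rm cov}$ is the expected time to visit all states, from the worst starting point. Talagrand's functional is
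$$\gamma=\gamma_2(V,\sqrt\kappa)=\inf\ \max_y\sum_{l\ge0}2^{l/2}\sqrt{\kappa(y,S_l)},$$
where the infimum is over sets with $|S_0|=1$ and $|S_l|\le2^{2^l}$.

**Previous results.** Aldous and Fill [AF] asked whether the cover time of a graph can be approximated within a constant factor in deterministic polynomial time. Exact computation is #P-hard [Ag].

- Matthews [M] gave a factor $O(\log n)$ for every chain.
- For reversible chains, Kahn, Kim, Lovász and Vu [KKLV] obtained $O((\log\log n)^2)$. Ding, Lee and Peres [DLP] then proved $t_{\rm cov}\asymp\gamma^2$ and deduced a constant factor.
- Lehec [L] proved $t_{\rm cov}\le C\gamma^2$ for every chain; see [DA] for other non-reversible upper bounds. The converse fails: the directed cycle has $t_{\rm cov}=n-1$ and $\gamma^2\asymp n\log n$.
- Cover times of random digraphs have been found model by model, by Cooper and Frieze [CF], Caputo and Quattropani [CQ], and Cai and Perarnau [CP].

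To my knowledge, no factor $o(\log n)$ was known for general digraphs.

**Theorem 1.** There are a universal constant $C$ and a deterministic algorithm which, given any irreducible rational transition matrix, runs in time polynomial in the input length and outputs $F$ with $F/C\le t_{\rm cov}\le CF$.

The constant and the degree of the polynomial are very large. The second theorem says what remains of the formula of [DLP].

**Theorem 2.** The following hold for every irreducible chain, with universal $c,C>0$.

(a) If $H(x,y)\ge\theta\kappa(x,y)$ for all $x,y$, then $c\theta\gamma^2\le t_{\rm cov}\le C\gamma^2$.

(b) Run the chain in continuous time at rate one. Let $t_{\rm cov}(T)$ be the worst-case expected time until it has spent time $\pi(x)T$ at every $x$. If $T\ge C\gamma^2$, then $c\gamma\sqrt T\le t_{\rm cov}(T)-T\le C\gamma\sqrt T$.

**Outline.** Two mechanisms keep states unvisited. The first is Gaussian fluctuation of local times. We treat it without isomorphism theorems (§2), and combine its scales by Talagrand's greedy partitioning [T], as in [DLP] (§3). The second occurs in one-way corridors, where states far apart in $\kappa$ are almost always visited together. There a state survives only through many rare skips or unusually short visits. We show that two linear programs of polynomial size detect this (§§4–7).

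Throughout, $c$ and $C$ denote universal positive constants, and $B(x,\rho)$ is the closed $\kappa$-ball.

## 2. Local times

Let each visit to $x$ last an independent exponential time of mean $1/\pi(x)$. This gives a continuous-time chain with rates $\pi(x)P(x,y)$, for which counting measure is invariant. Up to a scalar, every irreducible rate matrix with invariant counting measure arises in this way. Let $L_x$ be the time spent at $x$, let $\tau_x$ be the hitting time of $x$, and put $\tau_A=\max_{x\in A}\tau_x$.

We use the occupation identity [AF, Ch. 2]: at an integrable stopping time at which the chain is back at its starting point, $\mathbb EL_y$ equals the expected number of steps, for every $y$. It gives
$$g_o(x,y):=\mathbb E_xL_y(\tau_o)=H(x,o)+H(o,y)-H(x,y).$$
Hence $g_o(x,x)=\kappa(o,x)$ and
$$g_o(x,x)+g_o(y,y)-g_o(x,y)-g_o(y,x)=\kappa(x,y).\tag{1}$$

Indexed by $L_o$, the excursions from $o$ form a Poisson process with an intensity $\nu$. For $x\neq o$, those hitting $x$ have rate $1/\kappa(o,x)$, and each spends an exponential time of mean $\kappa(o,x)$ at $x$. By the Markov property, $\nu(L_xL_y)=g_o(x,y)+g_o(y,x)$.

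Define
$$K_o(A)=\mathbb E_oL_o(\tau_A),\qquad K(A)=\max_{o\in A}K_o(A).$$
Thus $K_o(A)$ is the expected number of steps to cover $A$ and return to $o$. It is monotone and subadditive in $A$, with $K_o(\{y\})=\kappa(o,y)$ and $|K_o(A)-K_{o'}(A)|\le\kappa(o,o')$. Also $t_{\rm cov}\le K(V)\le2t_{\rm cov}$. A union bound gives
$$K_o(A)\le\rho(1+\log|A|)\quad\text{for }A\subset B(o,\rho).\tag{2}$$

**Lemma 1.** Let $A\subset B(z,b)$. All starting points below are arbitrary.

(a) $\mathbb P\big(|\sqrt{L_z(\tau_A)}-\sqrt{K_z(A)}|\ge u\big)\le4e^{-cu^2/b}$.

(b) If $m$ independent chains are each run until $L_z=b$, they cover $A$ with probability at most $3^me^{-cK_z(A)/b}$.

(c) For $s\le t$, the probability that at some time $L_x\ge t$ and $L_y\le s$ is at most $e^{-(\sqrt t-\sqrt s)^2/\kappa(x,y)}$.

Part (c) is classical (compare [KKLV]). Concentration as in (a) was proved for reversible chains by Zhai [Zh].

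*Proof.* For $U\subset A$, call $K_z(U)-K_z(U\setminus\text{range})$ the *progress* of a path. It increases only at visits to $A$, by at most $b$ each time.

From $y\in A$, the expected progress before $\tau_z$ is at most $\kappa(z,y)\le b$. Indeed, a chain started at $z$ can commute with $y$ and then cover what remains. Let $\Delta$ be the progress of a path stopped at $z$. Stopping when the progress first exceeds $u\geq0$ and using Markov's inequality gives
$$\mathbb P(\Delta>u+3b)\le\tfrac12\mathbb P(\Delta>u).$$
The same holds under the excursion measure $\nu$ at $z$. Conditioning on the first excursion gives $\nu(\Delta)=1$ whenever $U\not\subset\{z\}$. So, for $|\theta|\le c/b$,
$$\mathbb Ee^{\theta\Delta}\le2,\qquad \nu(e^{\theta\Delta}-1)\le\theta+\theta^2\int_0^\infty ue^{|\theta|u}\,\nu(\Delta>u)\,du\le\theta+Cb\theta^2.$$

Let $D_t$ be the progress made by local time $t$ at $z$. Then $\exp\{\theta D_t-(\theta+Cb\theta^2)t\}$, stopped when $U$ is covered, is a supermartingale of mean at most 2. In particular $\mathbb Ee^{cD_b/b}\le3$. Applying this to the $m$ chains in turn gives (b).

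With $\Theta=L_z(\tau_A)$ and $K=K_z(A)$, we also get
$$\mathbb E\exp\{\theta(K-\Theta)-Cb\theta^2\Theta\}\le2.$$
Take $\theta=c(K-t)/(b\max(K,t))$. This bounds $\mathbb P(\Theta\le t)$ for $t<K$, and $\mathbb P(\Theta\ge t)$ for $t>K$, by $2e^{-c(\sqrt K-\sqrt t)^2/b}$, proving (a).

Part (c) is the Chernoff bound for a sum of Poisson$(t/\kappa)$ many exponentials of mean $\kappa=\kappa(x,y)$. ∎

**Lemma 2 (growth).** There are universal rationals $c_1\in(0,1)$ and $C_1$, and a power $r$ of 4, with the following property. Let $z_1,\dots,z_N\in B(x,\rho)$ have pairwise distances greater than $\rho/r$. Let $z_i\in A_i\subset B(z_i,3\rho/r^2)$ and $K(A_i)\ge T$. Then
$$\sqrt{K(\textstyle\bigcup A_i)}\ge\sqrt T+c_1\min\Big\{\sqrt T,\sqrt{(\rho/r)\log N}\Big\}-C_1\sqrt\rho .$$

The planting argument below is inspired by Zadik's Bayesian proof of the majorizing measure theorem [Za].

*Proof.* Let $u$ be the minimum in the statement. By taking $C_1$ large, we may assume that $u^2/\rho$ exceeds any given constant.

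Let $N_j$ be the largest number of the $z_i$ that lie in a ball $B(z_l,2^{j+1}\rho/r)$ and have pairwise distances greater than $2^j\rho/r$. Nested maximal separated sets show that $N\le\prod_{j\ge0}N_j$. So $\log N_j\ge2^{-j-1}\log N$ for some $j$.

After discarding points, we obtain $b\in[\rho/r,2\rho]$, a centre $o=z_l$, and a $b$-separated set $Z\subset B(o,2b)$ of the $z_i$, with
$$u^2/2\le b\log|Z|\le u^2.$$
Put $\delta=1/48$, $c_1=\delta/16$, $\sqrt t=\sqrt T+2c_1u$ and $\theta=\delta u/(b\sqrt t)\le\delta/b$. Write $g=g_o$, and run the chain from $o$ until $L_o=t$.

For $z\in Z$, retain each excursion $e$ with probability $e^{-\theta L_z(e)}$. Let $\mathbb Q_z$ be the law of the retained process. Its density with respect to $\mathbb P$ has second moment
$$\exp\{t\nu((1-e^{-\theta L_z})^2)\}\le e^{4tb\theta^2}\le|Z|^{1/2}.$$
Let $Y$ minimize $L_y+t\theta g(y,y)$ over $y\in Z$. By Cauchy–Schwarz, the average over $z$ of $\mathbb Q_z(Y=z)$ is at most $|Z|^{-1/4}$. Fix $z$ with $\mathbb Q_z(Y=z)\le1/4$.

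Write $L=L'+L''$ for the independent retained and discarded parts, counting the time at $o$ in $L'$. Compute $Y$ from $L'$. Each $L'_y$ and $L''_y$ with $y\in Z$ has variance at most $4tb$, and
$$\mathbb EL'_z=\frac t{(1+\theta g(z,z))^2}\le t-2t\theta g(z,z)+12t\theta^2b^2,\qquad \mathbb EL''_y\le t\theta\,(g(y,z)+g(z,y)).$$
By definition, $L'_Y\le L'_z+t\theta(g(z,z)-g(Y,Y))$. By (1) and Chebyshev's inequality, with probability at least $1/2$ we have $Y\neq z$ and
$$L_Y\le t-t\theta\kappa(z,Y)+12t\theta^2b^2+C\sqrt{tb}\le t-\tfrac12\delta u\sqrt t.$$
On this event, $\sqrt{L_Y}\le\sqrt T-\delta u/8$.

By Lemma 1(a), the probability that some $A_i$ with $z_i\in Z$ is covered while $\sqrt{L_{z_i}}\le\sqrt T-\delta u/8$ is at most $4\exp(ru^2/\rho-cr^2u^2/\rho)$. This is at most $1/4$ for large $r$. Hence $\bigcup A_i$ is still uncovered with probability at least $1/4$. Lemma 1(a) now gives $\sqrt{K_o(\bigcup A_i)}\ge\sqrt t-C\sqrt\rho$. ∎

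## 3. The algorithm

Put $\eta=c_1/8$. A *radius* is an integer power of $r$. For every state $x$ and radius $\rho$, we compute $F(x,\rho)\ge M_0\rho$ such that
$$F(x,\rho)\le\max\{K(B(x,2\rho)),\,M_0\rho\},\tag{L}$$
$$K(B(x,\rho))\le\Lambda F(x,\rho).\tag{U}$$
Here $M_0$ and $\Lambda$ are universal, and $M_0\ge(C_1/\eta)^2$ is a power of 4. For $\rho<\min_{x\ne y}\kappa(x,y)$ we set $F=M_0\rho$, and both inequalities hold.

Call $T$ *admissible* for $\rho$ if it is a power of 4 and $M_0\rho\le T\le4\rho(1+\log_2n)$. The next proposition is proved in §§4–7.

**Proposition 3.** For large enough $M_0$ there is a polynomial-time test with the following properties. Its input is a state $o$, a radius $\rho$, an admissible $T$, and the values of $F$ at smaller radii.

(a) If those values satisfy (L) and the test accepts, then $K_o(B(o,2\rho))\ge T$.

(b) Suppose they satisfy (U) with $\Lambda$ above a universal constant, and the test rejects. Let $T/4\le T'\le T$ and
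$$A=\{y\in B(o,\rho):F(y,\rho/r^2)\le(1-\eta)T'\}.$$
Then $K_o(A)\le(1-\eta/2)\Lambda T'$.

**Proof of Theorem 1.** Write $f=\sqrt F$ and treat the radii in increasing order.

Given $(x,\rho)$, form the *greedy list* $z_1,z_2,\dots$. Here $z_i$ maximizes $f(\cdot,\rho/r^2)$ among the points of $B(x,\rho)$ at distance more than $\rho/r$ from $z_1,\dots,z_{i-1}$. Put $u_i=f(z_i,\rho/r^2)$. Let $f(x,\rho)$ be the largest of:

- (R0) $\sqrt{M_0\rho}$;
- (R1) $f(y,\rho/r)$, for $y\in B(x,\rho)$;
- (R2) $u_i+c_1\min\{u_i,\sqrt{\rho/r}\,\lfloor\sqrt{\log_4i}\rfloor\}-C_1\sqrt\rho$, for each $i$;
- (R3) $\sqrt T$, for each admissible $T$ accepted by the test at $(x,\rho)$.

Output $F(x,\rho)$ for any $x$ and the first radius $\rho\ge\max\kappa$. The number of radii and all bit lengths are polynomial in the input length. Since $K(V)\ge\max\kappa$, (L) and (U) put the output between $K(V)/\Lambda$ and $rM_0K(V)$. We prove both by induction on $\rho$.

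*Proof of (L).* Rules (R0), (R1) and (R3) are immediate. In (R2), if $u_i^2\le M_0\rho/r^2$, the value is at most $2u_i\le\sqrt{M_0\rho}$. Otherwise apply Lemma 2 to the balls $B(z_l,2\rho/r^2)$, $l\le i$.

*Proof of (U).* Put $T'=F(x,\rho)$ and $\rho_j=\rho/r^j$. For $y\in B(x,\rho)$, set $x_0=x$. Let $x_{j+1}$ be the first point of the greedy list of $(x_j,\rho_j)$ within distance $\rho_{j+1}$ of $y$, and let $i_{j+1}$ be its index in that list.

By (R1), $e_j=f(x_j,\rho_j)$ is nonincreasing. By greediness and (R1),
$$s_j:=f(x_{j+1},\rho_{j+2})\ge f(y,\rho_{j+2})\ge e_{j+3}.$$
Let $J$ be the first $j\geq0$ with $F(y,\rho_{j+2})\le(1-\eta)T'$. For $j<J$,
$$e_j-s_j+C_1\sqrt{\rho_j}\le2\eta\sqrt{T'}<c_1s_j.$$
So the minimum in (R2) is its second term, and
$$c\sqrt{\rho_j\log i_{j+1}}\le e_j-e_{j+3}+C\sqrt{\rho_j}.\tag{3}$$

Put $I_j=1+\sum_{l\le j}\log(4i_l^2)$. The sum of $e^{-I_j}$ over all finite index sequences is at most 1. Summing (3) and using the geometric decay of $\rho_j$ gives
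$$\sum_{j\le J}\sqrt{\rho_jI_j}\le C\sqrt{T'}.\tag{4}$$

The point $y$ lies in the set $A$ of Proposition 3(b) for $(x_J,\rho_J)$. We claim that $K_{x_J}(A)\le(1-\eta/2)\Lambda T'$. Let $T$ be the power of 4 in $(T',4T']$. If $T$ is admissible for $\rho_J$, it was rejected, because $e_J^2\le T'$. So the proposition applies. If $T$ is not admissible, (2) gives $K_{x_J}(A)\le T'$.

Run the chain from $x$ until $L_x=t$, where $\sqrt t=\sqrt{(1-\eta/2)\Lambda T'}+C'\sqrt{T'}$ and $C'$ is a large constant. Apply Lemma 1(c) and 1(a), with a union bound over index sequences. With probability at least $1/2$, for all $y$ simultaneously:

- $\sqrt{L_{x_j}}\ge\sqrt t-C\sum_{l\le j}\sqrt{\rho_lI_l}$ for every $j\le J$;
- the set $A$ is covered by the time $\sqrt{L_{x_J}}$ reaches $\sqrt{K_{x_J}(A)}+C\sqrt{\rho_JI_J}$.

By (4), $B(x,\rho)$ is then covered. Lemma 1(a) gives $\sqrt{K(B(x,\rho))}\le\sqrt t+C\sqrt\rho$. This is at most $\sqrt{\Lambda T'}$ for large $\Lambda$, because $C$ and $C'$ do not depend on $\Lambda$. ∎

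## 4. Passes

In §§4–7, fix $o$ and rescale time so that $\rho=1/8$. Put $\Omega_0=B(o,1/8)$ and $\Omega=B(o,1/4)$.

A *pass* is the chain killed at rate one while it is at $o$. It starts at $o$ unless stated otherwise, and $W$ denotes the set of points of $\Omega$ it visits. Concatenating $k$ independent passes gives the chain run until $L_o$ reaches an independent Gamma$(k)$ variable. The Green function of a pass is $1+g_o$.

For $x,y\in\Omega$, define
$$v(x)=1+\kappa(o,x)\in[1,\tfrac54],\qquad h(x,y)=\mathbb P_x(y\notin W)=1-\frac{1+g_o(x,y)}{v(y)},$$
$$\underline h(x,y)=\min\{h(x,y),h(y,x)\},\qquad d(x,y)=\mathbb P(\mathbf 1_{x\in W}\ne\mathbf 1_{y\in W}).$$
Then $\mathbb P(x\in W)=1/v(x)$, the function $h$ satisfies the triangle inequality, and $d$ is a pseudometric. Sets of small $d$-diameter are the corridors of the introduction.

Stars refer to the time-reversed chain, for which $g_o^*(x,y)=g_o(y,x)$. Reversing an excursion preserves its range, so $v$, $d$ and $K_o$ are unchanged. From (1) and the formula for $h$,
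$$\kappa(x,y)=v(y)h(x,y)+v(x)h(y,x),\tag{5}$$
$$v(x)h^*(y,x)=v(y)h(x,y)+v(x)-v(y).\tag{6}$$

**Lemma 4.**

(a) At each pair $(x,y)$ we have $\tfrac12\underline h\le d\le\min\{\kappa,\ 2\underline h+|v(x)-v(y)|\}$.

(b) If $|v(x)-v(y)|\le\kappa(x,y)/2$, then $d\le4(\underline h+\underline h^*)$ at $(x,y)$.

(c) A nonempty set $S$ of $d$-diameter at most $a$ contains points $s,s'$ with $h(s,y),h(y,s')\le4a$ for all $y\in S$.

(d) $\mathbb P(x\notin W,\ d(x,W)\le a)\le9a$.

(e) If $S$ is $a$-separated in $d$, with $0<a\le1$, then $\log|S|\le4(K_o(S)+1)/a$.

*Proof.* (a) For the lower bound, stop the pass when it hits $\{x,y\}$. For the upper bounds, write $d=\mathbb P(x\in W,y\notin W)+\mathbb P(y\in W,x\notin W)$. The two terms are at most $h(x,y)$ and $h(y,x)$, and they differ by $|1/v(x)-1/v(y)|$.

(b) Say $\underline h=h(x,y)$, and put $a=\underline h+\underline h^*$. If $\underline h^*=h^*(y,x)$, then (6) gives $|v(x)-v(y)|\le5a/4$. If $\underline h^*=h^*(x,y)$, then (5) and (6) give $\kappa=v(y)a+v(x)-v(y)$, so $\kappa\le5a/2$. In both cases (a) finishes the proof.

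(c) Every pair in $S$ has a direction in which $h\le2a$. In a tournament, a vertex of maximum out-degree reaches every vertex within two steps. This gives $s$, and maximum in-degree gives $s'$.

(d) Apply (c) to the $d$-ball of radius $a$ about $x$. A pass hits this ball and misses $s'$ with probability at most $8a$, and $d(x,s')\le a$.

(e) Choose $S'\subset S$ with $|S'|\ge a|S|$ on which $v$ varies by at most $a/2$. For distinct $x,y\in S'$, part (a) gives $\mathbb E_xL_o(\tau_y)\ge h(x,y)\ge a/4$. Following Matthews, order $S'$ at random. The $i$-th point is visited after all its predecessors with probability $1/i$. Hence $K_o(S')\ge\frac a4(\log|S'|-1)$, which implies the claim. ∎

For $S\subset\Omega$, let $\phi_k(S)$ be the minimum, over all starting points, of the probability that $k$ independent passes fail to cover $S$. It is increasing in $S$, and $\phi_0(S)=1$ for nonempty $S$.

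**Lemma 5 (gluing).** Suppose $h(y,x)\ge b$ whenever $x\in G_i$, $y\in G_l$ and $i<l$, where $0<b\le 1$. Then
$$\phi_k\Big(\bigcup_iG_i\Big)\ge\tfrac12\min\Big\{b^k,\sum_i\phi_k(G_i)\Big\}.$$

*Proof.* Let $q$ be the left side, and use starting points that attain it. Fix $i$ and stop each pass when it first hits $G_i$.

If the stopped passes have missed a point of an earlier set, that point is never visited with conditional probability at least $b^k$. So they cover the earlier sets with probability at least $1-q/b^k$. Given the stopped passes, $G_i$ ends up uncovered with probability at least $\phi_k(G_i)$.

Summing over the index of the first uncovered set gives $q\ge(1-q/b^k)\sum_i\phi_k(G_i)$. ∎

**Lemma 6 (amplification).** Let $\lambda,k\ge1$. If $S$ has $d$-diameter at most $1/(128\lambda^2)$ and $\phi_k(S)\ge\lambda^{-k}$, then $K_o(S)+1\ge k/(128\lambda^2)$.

*Proof.* Put $\theta=(4\lambda)^{-2}$. By Lemma 4(c), choose $s$ with $h(s,y)\le\theta/2$ for all $y\in S$. Let $\mathcal R_0$ be the family of nonempty subsets of $S$, and put
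$$\mathcal R_{i+1}=\{U\subset S:\mathbb P_s(U\setminus W\in\mathcal R_i)\ge\theta\}.$$
These families are upward closed and nested. The *rank* of $U$ is the number of $i<k$ with $U\in\mathcal R_i$.

If the unvisited set has rank in $[1,k-1]$, a pass from $s$ lowers the rank with probability more than $1-\theta$. So $S$ has rank greater than $k/2$, since otherwise $\phi_k(S)\le2^k\theta^{k/2}<\lambda^{-k}$.

A pass from $s$ lowers the rank of any set by at most 1 with probability at least $\theta$. The same therefore holds from any $y\in S$ with probability at least $\theta/2$. In particular, deleting one point lowers the rank by at most 1.

Let $R$ be the largest expected loss of rank in one pass, over all sets and starting points. Restarting when the loss reaches 2 gives $R\le2+(1-\theta/2)R$, so $R\le4/\theta$. The number of passes needed to cover $S$ thus has mean at least $k\theta/8$. This mean equals $K_o(S)+1$. ∎

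## 5. The test

Define
$$b_j=2^{-2^j},\qquad j(a)=\min\{j\geq 0:b_j\le a\},\qquad \ell(a)=\log_2(1/a),\qquad w(a)=a/\ell(a)^5.$$
Let $j_*$ be the least $j$ with $2b_j\le\rho/r^2$, and put $\zeta=b_{j_*}^{701}$.

The remaining constants are chosen in this order:

1. a small dyadic $\varepsilon\le2^{-800}$;
2. a large even integer $M\ge8/\varepsilon$;
3. a large integer $j_1>j_*+5$;
4. $M_0$, and finally $\Lambda$.

Put $m=MT$. This is an even integer of size $O(\log n)$. Since $T$ is admissible, taking $M_0$ large makes both $T$ and $n$ large.

An *atom* $\alpha$ has a position $x_\alpha\in\Omega_0$ and a depth $J_\alpha$. There are two kinds.

- A **skip atom** is a position together with a *schedule* $a_1\ge\dots\ge a_m$ of powers of 2 in $[n^{-2}/2,\varepsilon]$. Its depth is $j(a_m)$.
- For $j\ge j_1$, let $\beta_j$ be the smallest number $\rho/r^i$ that is at least $2b_j$. Call $x$ *$j$-thick* if $F(x,\beta_j)\ge T\sqrt{b_j}$. A **thick atom** is such a pair $(x,j)$. Its depth is $j-5$.

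Let $N_j(z)$ be the set of atoms with $\kappa(x_\alpha,z)\le b_j$ and $J_\alpha\ge j$. Let $D(z;a_1,\dots,a_i)$ be the set of skip atoms whose schedule begins with $a_1,\dots,a_i$ and which satisfy $d(x_\alpha,z)\le a_i$.

For each kind of atom, consider the linear program that maximizes the total mass $|\mu|$ of a nonnegative measure on the atoms of that kind, subject to
$$\mu(N_j(z))\le b_j^{700m},\tag{7}$$
$$\mu\big(N_j(z)\cap D(z;a_1,\dots,a_i)\big)\le\zeta^m\,b_j^{700m}\,w(a_1)\cdots w(a_i).\tag{8}$$
These are imposed for all $z\in\Omega_0$, all $j\ge0$, and all schedule prefixes with $1\le i\le m$. Constraint (8) is void for thick atoms.

Let $Z$ be a maximal $\varepsilon$-separated subset of $(\Omega_0,d)$. Build a set $Z'$ of $\min\{\lceil\log_2n\rceil,|\Omega_0|\}$ points by repeatedly adding a new point of $\Omega_0$ farthest in $d$ from those already chosen.

**The test accepts if $|Z|>3^m$, or $K_o(Z')\ge T$, or one of the two programs has value at least $\zeta^m$.**

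The test runs in polynomial time. The values of $d$ come from linear systems, and so does $K_o(Z')$, with at most $2n^2$ unknowns. A schedule is a monotone sequence of $O(\log n)$ terms taking $O(\log n)$ values, so there are $n^{O(1)}$ schedules. Thickness forces $F(x,\beta_j)>M_0\beta_j$, so only computed radii give thick atoms. Constraints with $j$ above all depths are void.

## 6. Proof of Proposition 3(a)

Assume $K_o(\Omega)<T$. Then $K_o(Z')<T$, and Lemma 4(e) gives $|Z|\le e^m$. It remains to rule out a feasible $\mu$ with $|\mu|\ge\zeta^m$. After restricting such a $\mu$ to one $d$-ball of radius $\varepsilon$, we have $|\mu|\ge\zeta^me^{-m}$.

We organize part of $\mu$ into a tree to which Lemma 5 applies, and then use Lemma 6.

### An ordered tree

**Lemma 7.** For $b\le1/2$ there is a random sequence of disjoint sets $G_1,G_2,\ldots\subset\Omega$ such that:

(i) each $G_i$ has $\kappa$-diameter at most $b^2$;

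(ii) if $x\in G_i$, $y\in G_l$ and $i<l$, then $h(y,x),h^*(x,y)\ge4b^{32}$ and $|v(x)-v(y)|\le\kappa(x,y)/2$;

(iii) each point of $\Omega$ lies in $\bigcup G_i$ with probability at least $b^{250m}$.

*Proof.* Put $a=b^2/100$. We make three independent random choices.

*First,* divide $[1,5/4]$ into at most $b^{-32}$ intervals of length at most $b^{32}$. Keep the points whose value of $v$ lies in a uniformly chosen interval.

*Second,* use exponential shifts, as in [MPX]. Take a maximal $a/4$-separated set in $(\Omega,d)$. By Lemma 4(e), it has at most $e^{16m/a}$ points $z$. Give them independent exponentials $R_z$ of rate $128m/a^2$.

Keep $x$ if all $R_z\le a/4$ and the largest value of $R_z-d(x,z)$ exceeds all the others by at least $a^2$. By memorylessness, this has probability at least $e^{-128m}-e^{-16m/a}\ge e^{-129m}$.

Group the kept points by their maximizer. Each group has $d$-diameter at most $a$, and distinct groups are at $d$-distance at least $a^2$. By Lemma 4(a) and the first choice, $\underline h\ge a^2/4$ between distinct groups. Order the groups arbitrarily.

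*Third,* split each group. Inside it, $\underline h\le2a$. Take a maximal $10a$-separated subset of the group for $\kappa$. By (5), each pair of its points has $h\le2a$ in one direction and $h\ge6a$ in the other. By the triangle inequality the relation $h\le2a$ is transitive on this subset. So we can list it with
$$h(z_i,z_l)\le2a,\qquad h(z_l,z_i)\ge6a\qquad(i<l).$$

For $x$ in the group, let $i(x)$ be the largest $i$ with $h(z_i,x)\le2a$, or $0$ if there is none. Then $h(x,z_{i(x)+1})\le2a$ whenever that point exists. If $i(y)\ge i(x)+2$, then
$$6a\le h(z_{i(y)},z_{i(x)+1})\le4a+h(y,x),$$
so $h(y,x)\ge2a$.

Some $z_l$ has $\kappa(x,z_l)\le10a$. If $l\le i(x)$, then $h(x,z_{i(x)})\le12a$, so $\kappa(x,z_{i(x)})\le18a$. If $l>i(x)$, then similarly $\kappa(x,z_{i(x)+1})\le18a$.

Choose at random one of these two alternatives and a parity for $i(x)$. Keep the matching points, and split them into sets ordered by $i(x)$.

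This gives (i), and $h(y,x)\ge a^2/4$ in (ii). The rest of (ii) follows from (5), (6) and the first choice. Finally, $b^{32}e^{-129m}/4\ge b^{250m}$, which gives (iii). ∎

Build a random tree of *cells*. The root is $\Omega$, at depth 0. The children of a cell of depth $j$ are its nonempty intersections with an independent sample from Lemma 7, with $b=b_j$. Cells of depth $j$ have $\kappa$-diameter at most $b_j$.

An atom *belongs* to a cell $Q$ of depth $j$ if $x_\alpha\in Q$ and $J_\alpha\ge j$. We write $\mu(Q)$ for the mass of such atoms.

Let $q_j(x)\ge b_j^{250m}$ be the probability that $x$ lies in a cell of depth $j$. An atom *survives* if its position lies in a cell of depth $J_\alpha$. Give a surviving atom mass $\mu'(\alpha)=\mu(\alpha)/q_{J_\alpha}(x_\alpha)$, and the other atoms mass zero. Then $\mathbb E\mu'=\mu$.

For atoms $\alpha$ and $\alpha'$, let $l$ be the largest integer with $\alpha'\in N_l(x_\alpha)$. Either $J_{\alpha'}=l$, or the two positions cannot share a cell of depth $l+1$ and are treated independently from then on. In both cases,
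$$\mathbb E[\mu'(\alpha')\mid\alpha\text{ survives}]\le b_{l+1}^{-250m}\mu(\alpha')=b_l^{-500m}\mu(\alpha').$$
Sum over $l\ge j$. Given that $\alpha$ survives, $\mu'$ satisfies (7) and (8) at $z=x_\alpha$ in expectation, with $2b_j^{200m}$ in place of $b_j^{700m}$.

Put $\omega_j=b_j^{100m}$. Delete $\alpha$ if one of these bounds, for some $j$ and (in (8)) some prefix of its own schedule, fails for $\mu'$ with $\omega_j$ in place of $b_j^{700m}$. By Markov's inequality, the conditional probability of deletion is at most $2(m+1)\sum_j\omega_j\le1/2$.

We can therefore fix a tree and a measure on surviving atoms, again called $\mu$, with $|\mu|\ge\zeta^me^{-m}/2$ and
$$\mu(Q)\le\omega_j,\qquad \mu\big(Q\cap D(x_\alpha;a_1,\dots,a_i)\big)\le\xi\,\omega_j\,w(a_1)\cdots w(a_i).\tag{9}$$
Here $\xi=\zeta^m$ and $Q$ is any cell of depth $j$. The second bound holds for every skip atom $\alpha$ of the support that belongs to $Q$, and every prefix of its schedule.

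### Thick atoms

Attach to a thick atom $(x,j)$ the ball $B=B(x,b)$, where $b=2\beta_j\in[4b_j,4rb_j]$. By (L), $K_x(B)\ge T\sqrt{b_j}-b$.

From any starting point, a pass has $L_x\le b$ with probability at least $b/2$. By Lemma 1(b),
$$\phi_m(B)\ge(b/2)^m-3^me^{-cT/\sqrt{b_j}}\ge b_j^m,$$
provided $j_1$ is large in terms of $M$.

Let $S(Q)$ be the union of the balls of the atoms of $\mu$ belonging to $Q$. We claim that $\phi_m(S(Q))\ge4^l\mu(Q)$ for each cell $Q$ of depth $l$, by induction from the deepest cells.

If one of these atoms has depth exactly $l$, its ball alone gives $b_{l+5}^m=b_l^{32m}\ge4^l\omega_l$. Otherwise all the balls have radius at most $b_l^{32}$. Since $h\le\kappa$, Lemma 5 then applies to the sets $S(Q')$ of the children, with parameter $b_l^{32}$. It gives
$$\phi_m(S(Q))\ge\tfrac12\min\{b_l^{32m},4^{l+1}\mu(Q)\}\ge4^l\mu(Q).$$

So $S=S(\Omega)$ has $d$-diameter at most $3\varepsilon$, and $\phi_{m/2}(S)\ge\phi_m(S)\geq\zeta^me^{-m}/2$.

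### Skip atoms

For the induction we allow shorter schedules. An atom keeps its depth when entries are deleted, so its depth is at least $j(a)$ for every entry $a$.

**Lemma 8.** Let $\mu$ be carried by surviving skip atoms that belong to a cell $Q_0$ of depth $j_0$. Suppose their schedules have length $k_1+k_2\le m$, with entries at most a dyadic $\bar a\le\varepsilon$. Suppose (9) holds for $Q_0$ and its descendants, with some $\xi\in(0,1]$. Then the set $S$ of positions satisfies
$$\Phi(S):=\phi_{k_1}(S)+\phi^*_{k_2}(S)\ge|\mu|-4\xi\,w(\bar a)\,\omega_{j_0}.$$

*Proof.* This is trivial if $k_1=0$ or $k_2=0$. Otherwise we induct on $k_1+k_2$.

*Assigning atoms to cells.* Fix $a$ and write $w'=\xi w(a)$. Process $Q_0$ and its descendants from the deepest upward. At a cell $Q$ of depth $j$, consider the unassigned atoms that belong to $Q$ and have first entry $a$. If their mass is at least $2w'\omega_j$, assign all of them to $Q$, and call this part $\mu_{Q,a}$.

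By (9), an assignment happens only when $j<j(a)$, because deeper cells have $d$-diameter at most $a$. So every assigned atom belongs to a child of $Q$. By construction, $\mu_{Q,a}(Q')<2w'\omega_{j'}$ for every proper descendant $Q'$ of depth $j'$.

Summed over $a$, the mass never assigned is at most $4\xi w(\bar a)\omega_{j_0}$.

*Runs of children.* Split the children of $Q$ into consecutive runs whose $\mu_{Q,a}$-masses lie in $[2w'\omega_j,6w'\omega_j]$. Let $\sigma$ be the restriction of $\mu_{Q,a}$ to one run, and let $I$ be its set of positions.

By (9), pairs with $d>a$ carry at least half of $\sigma\otimes\sigma$. Such a pair is separated somewhere in the tree, so Lemmas 7(ii) and 4(b) give $\underline h+\underline h^*\ge a/4$. By symmetry between the chain and its reversal, assume that
$$\iint\underline h\,d\sigma\,d\sigma\ge a|\sigma|^2/16.$$
From any starting point, $\mathbb P(x\notin W)+\mathbb P(y\notin W)\ge\underline h(x,y)$. So one pass misses an expected $\sigma$-mass of at least $a|\sigma|/32$.

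Restrict $\sigma$ to the atoms missed by this pass, delete their first entries, and divide by $6w'$. The result satisfies the hypotheses in $Q$, with $\xi=1$ and $\bar a=a$. By induction and the monotonicity of $\phi^*_{k_2}$,
$$\Phi(I)\ge\min_s\mathbb E_s\big[\phi_{k_1-1}(I\setminus W)+\phi^*_{k_2}(I\setminus W)\big]\ge\frac{a|\sigma|}{192w'}-4w(a)\omega_j\ge\frac{\ell(a)^5}{200}\,|\sigma|.\tag{10}$$

*Gluing.* Consider subsets $G_i$ of distinct children, or of distinct runs, of a cell of depth $j$. Apply Lemma 5 to the chain, and in the opposite order to its reversal. This gives
$$\Phi\Big(\bigcup G_i\Big)\ge\tfrac12\min\Big\{b_j^{32m},\sum\Phi(G_i)\Big\}.\tag{11}$$

Let $u$ be the total mass assigned to $Q$, and $u'$ the total mass assigned to its proper descendants. Both are at most $\omega_j\le4^{-j-1}b_j^{32m}$. We show, from the deepest cells upward, that $\Phi(S\cap Q)\ge4^j(u+u')$.

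Applying (11) to the children gives $\Phi(S\cap Q)\ge2\cdot4^ju'$.

Suppose $u>0$. Since $\sum_a\ell(a)^{-2}\le1$, some $a$ has $|\mu_{Q,a}|\ge u/\ell(a)^2$. As $j<j(a)$, we have $\ell(a)\ge\max\{2^j,800\}$, so $\ell(a)^3/200\ge4^{j+1}$. Now (10) and (11), applied to the runs, give $\Phi(S\cap Q)\ge2\cdot4^ju$.

Averaging the two bounds proves the claim. Taking $Q=Q_0$ proves the lemma. ∎

Apply Lemma 8 at the root, with $k_1=k_2=m/2$ and $\xi=\zeta^m$. It gives $\Phi(S)\ge\zeta^me^{-m}/4$.

### Conclusion

For either kind of atom, we have found $S\subset\Omega$ of $d$-diameter at most $3\varepsilon$ with
$$\max\{\phi_{m/2}(S),\phi^*_{m/2}(S)\}\ge(\zeta/8)^m.$$
Put $\lambda=(8/\zeta)^2$, which depends only on $r$. Take $\varepsilon\le1/(384\lambda^2)$ and $M\ge512\lambda^2$. Lemma 6, applied to the chain or its reversal, gives $K_o(S)+1\ge2T$. This contradicts $K_o(\Omega)<T$. ∎

## 7. Proof of Proposition 3(b)

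Suppose the test rejects but $K_o(A)>(1-\eta/2)\Lambda T'$. We build a feasible measure of mass at least $\zeta^m$ from the law of an unvisited point.

Run $k=\lfloor(1-3\eta/4)\Lambda T'\rfloor$ independent passes. Since $\Lambda$ is chosen last, $k/m$ exceeds any required function of the other constants. By Lemma 1(a) and concentration of the Gamma distribution, some $X\in A$ is unvisited with probability at least $0.9$.

### Many passes narrowly miss $X$

Rejection and (2) give $K_o(Z\cup Z')\le2m$. By Lemma 1(a), any specified $\lceil k/2\rceil$ passes cover $Z\cup Z'$ except with probability $e^{-ck}$. Take a union bound over sets of at most $c_0k$ passes, for a small universal $c_0$. With probability at least $0.9$, each point of $Z\cup Z'$ is then visited by at least $c_0k$ passes.

Let $a_0$ be the covering radius of $Z\cup Z'$ in $(\Omega_0,d)$. If $a_0>0$, then $Z'$ is $a_0$-separated and has at least $\log_2n$ points. So Lemma 4(e) gives
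$$a_0\le\min\{\varepsilon,\ CT/\log\log n\}.\tag{12}$$

By Lemma 4(d), a pass misses some $x$ with $d(x,W)\le n^{-2}$ with probability at most $9/n$. With probability at least $0.9$, fewer than $c_0k/2$ passes do so.

Thus, with probability at least $1/2$, there are an unvisited $X\in A$ and at least $c_0k/2$ passes with $d(X,W)\in(n^{-2},a_0]$. We work on this event and choose $X$ by a fixed rule.

### A random atom

The *scale* of each of these passes is the power $a$ of 2 with $a<d(X,W)\le2a$. Sort the passes by decreasing scale and put $k_0=\lfloor c_0k/6\rfloor$. Call the first $k_0$ *early*, the next $k_0$ *middle*, and the next $k_0$ *late*.

Group the middle passes into consecutive pairs, with scales $a'\ge a$. Call a pair *tame* if $a'\le\ell(a)^{-9}$.

Across a pair that is not tame, $\ell$ increases from $\ell(a')\ge800$ to more than $2^{\ell(a')/9}$. Also, $\ell$ never exceeds $2\log_2n+1$. So there are $O(\log^*n)$ such pairs, which is $O(T)$ if $T\ge\sqrt{\log\log n}$.

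If $T<\sqrt{\log\log n}$, then (12) gives $\ell\ge c\log\log\log n$ from the start, and there are only $O(1)$ such pairs. In both cases at least $m$ pairs are tame. The second scales of the first $m$ tame pairs form a schedule $a_1\ge\dots\ge a_m$.

If $X$ is $j$-thick for some $j_1\le j\le j(a_m)$, output the thick atom $(X,j)$ with the least such $j$. Otherwise output the skip atom $(X;a_1,\dots,a_m)$. In both cases the depth $J$ of the output satisfies
$$J\le j(a_m),\qquad X\text{ is not }j\text{-thick for }j_1\le j\le J.\tag{13}$$
Let $\mu_0$ be the sub-probability law of the output. It has mass at least $1/2$.

### Constraint (7)

Let $j\ge j_*$. The set $S=A\cap B(z,b_j)$ lies in $B(y,\rho/r^2)$ for any $y\in S$. So (U) gives $K_o(S)\le(1-\eta)\Lambda T'+1$. By Lemma 1(a),
$$\mu_0(N_j(z))\le e^{-ck}.\tag{14}$$

Now let $j\ge j_1$ and $b=b_j$. Let $S$ be the set of points of $A\cap B(z,b)$ that are not $j$-thick. If $S$ is empty, then $\mu_0(N_j(z))=0$ by (13). Otherwise fix $y\in S$. Then $S\subset B(y,2b)$, and (U) gives
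$$K_y(S)\le\Lambda T\sqrt b\le8k\sqrt b.$$

If the output lies in $N_j(z)$, then (13) gives $X\in S$ and $a_m<\sqrt b$. Hence the late passes all satisfy $d(y,W)\le3\sqrt b$, and they fail to cover $S$. We claim that, for any specified $k_0$ passes,
$$\mathbb P\big(\text{all have }d(y,W)\le3\sqrt b,\text{ and they fail to cover }S\big)\le b^{k_0/10}.\tag{15}$$

By Lemma 4(d), one pass has both $d(y,W)\le3\sqrt b$ and $L_y\le b^{1/4}$ with probability at most $27\sqrt b+b^{1/4}\le2b^{1/4}$. The probability that at least half of the $k_0$ passes do so is at most $2^{k_0}(2b^{1/4})^{k_0/2}$.

On the rest of the event in (15), their total local time at $y$ is at least $k_0b^{1/4}/2\ge4K_y(S)$, while $S$ is uncovered. By Lemma 1(a), this has probability at most $4\exp(-ck_0b^{-3/4})$. This proves (15) for large $j_1$.

Summing over the possible sets of late passes gives $\mu_0(N_j(z))\le2^kb_j^{k_0/10}\le b_j^{k_0/20}$ for $j\ge j_1$. Use (14) for $j_*\le j<j_1$. For large $\Lambda$, the measure $\mu_0$ then satisfies (7) for all $j\ge j_*$.

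### Constraint (8)

Let $E(a)$ be the event that a pass misses $z$ and has $d(z,W)\le3a$. By Lemma 4(d), it has probability at most $27a$.

Suppose the output lies in $D(z;a_1,\dots,a_i)$. Since $d(z,X)\le a_i$, every pass of scale $a\ge a_i$ satisfies $E(a)$. So the early passes satisfy $E(\varepsilon)$. For each $l\le i$, the two passes of the $l$-th tame pair satisfy $E(\ell(a_l)^{-9})$ and $E(a_l)$.

Let $n_a$ be the multiplicity of $a$ in the prefix. The number of ways to choose the passes playing these roles, together with the late passes, is at most
$$3^k\prod_a\Big(\frac{k^{n_a}}{n_a!}\Big)^2\le3^ke^{2k}\prod_{l\le i}\ell(a_l)^4.$$
Here we used $(k/\ell^2)^s/s!\le e^{k/\ell^2}$ and $\sum_a\ell(a)^{-2}\le1$. By independence of the passes,
$$\mu_0(D(z;a_1,\dots,a_i))\le C^k(27\varepsilon)^{k_0}\prod_{l\le i}w(a_l)\le e^{-k}\prod_{l\le i}w(a_l),$$
provided $\varepsilon$ is small.

For $j\ge j_1$, intersecting with $N_j(z)$ multiplies this bound by $b_j^{k_0/10}$, since the event in (15) involves only the late passes. For $j<j_1$, the factor $e^{-k}$ already suffices. So $\mu_0$ satisfies (8) for all $j$ when $\Lambda$ is large.

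### Conclusion

The measure $b_{j_*}^{700m}\mu_0$ also satisfies (7) for $j<j_*$, so it satisfies every constraint. Its restriction to one of the two kinds of atoms has mass at least $b_{j_*}^{700m}/4\ge\zeta^m$. The test therefore accepts, a contradiction. This completes the proofs of Proposition 3 and Theorem 1. ∎

## 8. Proof of Theorem 2

Run the greedy construction of §3 with the true values $f(x,\rho)=\sqrt{K(B(x,2\rho))}$. Start from the first radius $\rho_0\ge\max\kappa$, and never stop. By monotonicity and Lemma 2, $f$ dominates the quantities in (R1) and (R2).

Let $S_0=\{x_0\}$. For $l\ge1$, let $S_l$ consist of the endpoints $x_j$ of the index sequences with $I_j\le2^{l-1}$. Since $\sum e^{-I_j}\le1$, we have $|S_l|\le2^{2^l}$. It follows that
$$\gamma\le C\max_y\sum_j\sqrt{\rho_jI_{j+1}}\le C\sqrt{\rho_0}+C\max_y\sum_j\sqrt{\rho_j\log i_{j+1}}.\tag{16}$$

**(a)** The upper bound is Lehec's [L]. Matthews' lower bound, applied to the greedy list, gives $e_j^2\ge\theta\rho_{j+1}(\log i_{j+1}-1)$. Use this when $s_j^2\le\frac14\theta\rho_{j+1}\log i_{j+1}$, and use Lemma 2 otherwise. In both cases, (3) holds with its left side multiplied by $\sqrt\theta$. Summing and using (16) gives $\sqrt\theta\,\gamma\le C\sqrt{K(V)}$.

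**(b)** Define $K^T$ as we defined $K$, but require local time $T$ at each point rather than one visit. The continuous-time occupation identity gives $|K^T(V)-t_{\rm cov}(T)|\le\max\kappa\le4\gamma^2$.

Attach $N$ new leaves to every state, with rate $(\log N)/T$ in both directions. This does not change the chain observed on $V$, and each leaf is at distance $T/\log N$ from its parent. The local time at a parent when all its leaves have been visited is a maximum of $N$ independent exponentials, and tends to $T$ in $L^1$. Letting $N\to\infty$ shows that Lemma 1(a), and Lemma 2 for the balls used above, hold for $K^T$.

Apply Lemma 1(c) along the nearest points of near-optimal sets $S_l$. There are at most $2^{2^{l+1}}$ such sequences of length $l$. So, with probability at least $1/2$, all $y$ have $\sqrt{L_y}\ge\sqrt t-C\gamma$ when the point of $S_0$ has local time $t$. By Lemma 1(a),
$$\sqrt{K^T(V)}\le\sqrt T+C\gamma.$$

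Now run the greedy construction with $K^T$. All values of $f$ lie in $[\sqrt T,\sqrt T+C\gamma]$. When $T/\gamma^2$ is large, the minimum in (R2) is therefore always its second term, and (3) holds for all $j$. By (16),
$$\gamma\le C\big(\sqrt{K^T(V)}-\sqrt T+\sqrt{\rho_0}\big).$$

Finally, take $x,y$ at maximal distance. When $L_y=T$, the local time $L_x$ dominates a compound Poisson variable $\Xi$ with mean $T$ and variance $2T\kappa(x,y)$. By the central limit theorem,
$$K^T(V)\ge\mathbb E\max\{T,\Xi\}\ge T+c\sqrt{T\rho_0}.$$
This absorbs the term $\sqrt{\rho_0}$. Hence $\sqrt{K^T(V)}-\sqrt T\asymp\gamma$, which proves (b). ∎
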